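\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{cite}
\usepackage[table]{xcolor}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dom}{\mathrm{dom}\,}

\begin{document}

\title{\textbf{Tight bounds on the tile complexity of self-assembling almost any scaled-up shape non-cooperatively in 2D}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether shapes can be built efficiently in the plane without cooperative binding, that is, at temperature 1 in Winfree's abstract Tile Assembly Model. With cooperation, or with a second layer of tiles, every shape can be built at some scale from a tile set whose size is governed by the Kolmogorov complexity of the shape. It has long been suspected that nothing similar is possible with neither resource. However, the known linear lower bounds forbid either nondeterminism or glue mismatches.

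We prove a linear lower bound with no restriction on nondeterminism, mismatches or the location of the seed. For every polyomino $X$ that is not star-shaped, the temperature-1 tile complexity of $X$ at scale $c$ is $\Theta(c)$. This covers all but an exponentially small fraction of polyominoes, and the best previous lower bound that we know of is $\Omega\left(\frac{\log c}{\log\log c}\right)$. We also give shapes of Kolmogorov complexity $O(\log m)$ that require $\Omega(mc)$ tile types at every scale $c$, so the second layer used by the known non-cooperative constructions of scaled-up shapes cannot be removed. Our proof does not pump individual paths. It intersects the complete sets of paths that can grow from two copies of a tile type, and shows that this preserves the property of being impossible to block. Star-shaped targets, including the square, remain open.
\end{abstract}

\section{Introduction}
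\label{sec:intro}

Algorithmic self-assembly aims to build large structures from few kinds of parts, by letting the parts compute while they attach to each other. A basic question is which features of the attachment mechanism make such savings possible. We answer it for a broad class of shapes in Winfree's abstract Tile Assembly Model (aTAM) \cite{Winf98}.

In the aTAM, unit square tiles with glues on their sides attach one at a time to an assembly that starts from a seed tile. A tile may attach if its matching glues have total strength at least a threshold, the temperature. At temperature 2, a designer can make a tile wait for two of its neighbors, which is called cooperation. At temperature 1, one matching glue always suffices. A shape self-assembles in a system if growth always ends in exactly that shape, and its tile complexity is the least number of tile types in such a system. A system is directed if growth always ends in the same arrangement of tile types.

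The standard benchmarks are squares, rectangles and scaled-up versions of arbitrary shapes. At temperature 2, an $N\times N$ square needs only $O\left(\frac{\log N}{\log\log N}\right)$ tile types \cite{RotWin00,ACGH01}. Soloveichik and Winfree \cite{SolWin07} showed that every shape $X$ can be built at some scale from $O\left(\frac{K(X)}{\log K(X)}\right)$ tile types, where $K(X)$ is its Kolmogorov complexity. Cook, Fu and Schweller \cite{CFS11} discovered that a second layer of tiles (``just-barely 3D'') can stand in for cooperation, and both bounds were later obtained at temperature 1 in two layers \cite{FMS17,FS18}. Furcy, Summers and Withers \cite{FSW21} continued this comparison for thin rectangles. This line of work is motivated by the belief that the second layer is needed, that is, that temperature 1 in the plane cannot build shapes efficiently.

So far, this belief has been confirmed for restricted systems. Rothemund and Winfree \cite{RotWin00} built an $N\times N$ square from $2N-1$ tile types at temperature 1, and Ma\v{n}uch, Stacho and Stoll \cite{MSS10} proved that this is optimal for unique self-assembly without glue mismatches.\footnote{A preprint of Meunier \cite{Meu13} announces a bound that allows mismatches, for squares grown from a corner. Later papers \cite{MW17,IR24} treat the problem for squares as open, and we do not use that preprint.} For directed systems, the following theorem gives a linear lower bound for every shape.

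\begin{theorem*}[Ivanov and Regnault \cite{IR24}]
If a directed 2D temperature-1 system with tile set $T$ and seed $\sigma$ has a finite terminal assembly, then the width and height of that assembly are at most $7|\sigma|+58|T|+30$.
\end{theorem*}

This theorem is false without directedness. Meunier and Regnault \cite{MR19} gave systems with $n$ tile types whose terminal assemblies are all finite and have width $\Omega(n\log n)$. Much less is known about the limits of such unrestricted systems. Meunier, Regnault and Woods \cite{MRW20} proved that every sufficiently long path can be pumped or blocked, but their threshold is exponential, and a blocked path may be replaced by another one. Meunier and Woods \cite{MW17} showed that no single tile set reproduces, up to scale, the sets of terminal shapes of all temperature-1 systems. They also ruled out Turing machine simulations that stay in a rectangle and report their answer with a special tile in the last column, and they left other forms of efficient shape building open. Arguments based on the Window Movie Lemma \cite{WML14} give $\Omega\left(N^{1/k}\right)$ for a $k\times N$ rectangle \cite{FSW19}, but such bounds tend to a constant under scaling. To our knowledge, the best lower bound for a fixed shape at scale $c$ is the counting bound of \cite{RotWin00}, which holds at temperature 2 as well.

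\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|c||c|c|c|}\hline
 & Previous lower bound & New lower bound & Upper bound\\ \hline
$X^c$, with $X$ fixed and not star-shaped & $\Omega\left(\frac{\log c}{\log\log c}\right)$ & \cellcolor{gray!30}$\Omega(c)$ & $O(c)$\\ \hline
$F_m^c$, with $m$ and $c$ both varying & $\Omega\left(\frac{\log mc}{\log\log mc}\right)$ & \cellcolor{gray!30}$\Omega(mc)$ & $O(mc)$\\ \hline
\end{tabular}
\caption{\label{tbl:results}Tile complexity at temperature 1 in 2D, for unrestricted systems and large scales. The previous bounds come from counting and hold for almost all values of the parameters. The new bounds hold for all values.}
\end{table}

We close this exponential gap for almost every shape; see Table~\ref{tbl:results}. Write $X^c$ for the polyomino $X$ scaled by $c$. Recall that $X$ is star-shaped if one of its points sees all of its other points along segments inside $X$. Our main result is:

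\begin{theorem}
\label{thm:main}
If a polyomino $X$ is not star-shaped, then the tile complexity of $X^c$ at temperature 1 in 2D is $\Theta(c)$. More precisely, if $X$ fits in a $d\times d$ square, then it is at least $\frac{c-1}{4d}$ and at most $5c|X|$.
\end{theorem}

In a star-shaped polyomino, every row is an interval. There are $O(3.21^n)$ polyominoes of size $n$ with that property \cite{Kla65}, out of $\Omega(3.98^n)$ in total \cite{BMRR06}. So Theorem~\ref{thm:main} applies to all but an exponentially small fraction of polyominoes. It does not apply to rectangles, and we do not settle the tile complexity of the square.

Our second result is tight in the size of the shape as well as in the scale. Let the \emph{frame} $F_m$ be the border of a rectangle with $3$ rows and $m+2$ columns.

\begin{theorem}
\label{thm:frame}
For all $m,c\geq1$, the tile complexity of $F_m^c$ at temperature 1 in 2D is at least $\frac{mc-1}{12}$ and at most $10(m+3)c$.
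\end{theorem}

Since $K(F_m)=O(\log m)$, some scaled-up version of $F_m$ can be built from $O\left(\frac{\log m}{\log\log m}\right)$ tile types at temperature 2 \cite{SolWin07}, and also at temperature 1 in two layers \cite{FS18}. By Theorem~\ref{thm:frame}, one layer at temperature 1 requires $\Omega(m)$ tile types at every scale. Thus the theorem of Soloveichik and Winfree fails exponentially without cooperation in the plane.

Both results follow from Theorem~\ref{thm:notch}. Roughly, it says that a small tile set cannot reliably place a tile directly behind a large empty rectangle. From Meunier and Woods \cite{MW17} we borrow three ideas: following a glue that is visible along a ray, ordering paths from left to right, and letting a crashed path enclose everything on its left. Our new ingredient is to treat all paths that can grow from a tile as one object, which we call a family. A family is hard if no order of growth can shut it down before it reaches the target. We show that the \emph{intersection} of two hard families that start with the same tile type at similar heights is hard. The Window Movie Lemma needs two cuts to agree on all of their glues, and this is why its bounds decay with the height of the shape. We need them to agree on one tile.

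\section{Formal definition of the abstract Tile Assembly Model}
\label{sec:prelims}

We only need the 2D model at temperature 1. A \emph{location} is a point of $\Z^2$, and two locations are \emph{adjacent} if they are at distance 1. A \emph{tile type} assigns a \emph{glue}, consisting of a label and a nonnegative integer strength, to each side of a unit square. A \emph{tile} is a location together with a tile type. Tiles at adjacent locations \emph{bind} if their facing glues are equal and have positive strength.

Let $T$ be a finite set of tile types. An \emph{assembly} is a partial function $\alpha:\Z^2\dashrightarrow T$ with a nonempty connected domain. A temperature-1 \emph{tile assembly system} (TAS) is a triple $\T=(T,\sigma,1)$, where the \emph{seed} $\sigma$ is a single tile at an arbitrary location. An \emph{attachment} of $\alpha$ is a pair $(u,w)$ of adjacent locations, with $u\in\dom\alpha$ and $w\notin\dom\alpha$, such that some tile at $w$ would bind to the tile at $u$. Any such tile may be added to $\alpha$, whether or not its other glues match. An assembly is \emph{producible} if it results from $\sigma$ by a finite or infinite sequence of additions. A producible assembly with no attachment is \emph{terminal}, and $\T$ is \emph{directed} if it has exactly one terminal assembly.

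A \emph{polyomino} is a finite, nonempty, connected set $X\subseteq\Z^2$. It \emph{self-assembles} in $\T$ if every terminal assembly has domain $X$. Its \emph{tile complexity} $K^1_{SA}(X)$ is the least $|T|$ for which this happens, and its \emph{directed tile complexity} $K^1_{USA}(X)$ is the least $|T|$ for which it happens in a directed TAS. For $c\in\Z^+$, let
\[
X^c=\left\{(x,y)\in\Z^2 \;\middle|\; \left(\lfloor x/c\rfloor,\lfloor y/c\rfloor\right)\in X\right\}.
\]
Let $\overline X$ be the union of the squares $[x,x+1]\times[y,y+1]$ over $(x,y)\in X$. We call $X$ \emph{star-shaped} if some point of $\overline X$ is joined to every point of $\overline X$ by a segment contained in $\overline X$.

Every producible assembly extends to a terminal one. So if $X$ self-assembles in $\T$, then every producible assembly lies inside $X$.

\section{The lower bound}
\label{sec:lower}

Our lower bounds are consequences of the following theorem. It does not assume that the terminal assemblies have a common shape.

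\begin{theorem}
\label{thm:notch}
Assume: $\T=(T,\sigma,1)$ is a TAS; $R$ is a finite set of locations, lying in $H$ consecutive rows, that contains the domain of every producible assembly; $q\in\Z^2$, $a\in\Z^+$ and $b\in\N$; the rectangle
\[
Z=q+\left(\{-a,\ldots,-1\}\times\{-b,\ldots,b\}\right)
\]
is disjoint from $R$; and the seed is strictly west of every column of $Z$. If every terminal assembly has a tile at $q$, then
\[
|T|\geq\frac{a}{\lceil H/(b+1)\rceil}.
\]
\end{theorem}

For the rest of the proof we fix these data, assume that every terminal assembly has a tile at $q$, and translate so that $q=(0,0)$. The hypotheses are preserved by reflection in the $x$-axis, which swaps the north and south glues of every tile type. We call the reflected system the \emph{mirror image} of $\T$.

We begin with some geometric notation. The \emph{drawing} $[A]$ of a set $A$ of locations is the union of $A$ and all unit segments between adjacent locations of $A$. Let $o=(-1,0)\in Z$, and let $J=\left[-a-\frac12,0\right)\times\{0\}$. If $A\subseteq R$, then $[A]$ meets neither $J$ nor the convex hull of $Z$. The complement of an oriented simple closed polygonal curve has two components, which we call its \emph{left side} and its \emph{right side}.

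Fix an integer $M$ with $R\cup Z\subseteq(-M,M)^2$. For $-a\leq s\leq-1$, the \emph{gate} $G_s$ is the boundary of the rectangle
\[
\left[s-\tfrac12,\,M-s\right]\times[s-M,\,M-s].
\]
We traverse it counterclockwise, starting and finishing at the point $z_s=\left(s-\frac12,0\right)$ where it meets $J$. The gates are pairwise disjoint. Tiles only come near the west side of $G_s$, which runs southward between columns $s-1$ and $s$. The other three sides just connect the part south of $Z$ to the part north of $Z$.

An \emph{entry} at gate $s$ is a tile $(p,t)$ with $p=(s,y)\in R$. Necessarily $|y|>b$. Let $\mu(p)=\left(s-\frac12,y\right)$. The \emph{ray} $\rho(p)$ is the part of $G_s$ from $\mu(p)$ to the finish at $z_s$. Thus $\left(s-\frac12,r\right)$, with $|r|\leq M$, lies on $\rho(p)$ exactly when
\begin{equation}
\label{eq:ray}
(y>0\text{ and }0\leq r\leq y)\quad\text{or}\quad\left(y<0\text{ and }(r\leq y\text{ or }r\geq0)\right).
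\end{equation}

A \emph{path} from the entry is a finite sequence of tiles at distinct locations that starts with $(p,t)$, in which each tile binds to the previous one, and whose first step, if any, is not westward. We draw it as a polygonal curve that begins with the eastward half-step from $\mu(p)$ to $p$. A step \emph{crosses} a curve if its unit segment meets the curve. The \emph{parent} of a path with at least two tiles is obtained by deleting the last one.

Take two paths from the same entry, neither a prefix of the other. After their longest common prefix, each turns left, goes straight or turns right. The one that turns further left is \emph{left of} the other. If they step to the same location with different tile types, a fixed ordering of $T$ decides which is left.

\begin{definition}
\label{def:family}
A \emph{family} at gate $s$ is a nonempty, prefix-closed set $\F$ of paths from one entry $(p,t)$ at gate $s$, such that every location of these paths lies in $R$ and none lies immediately west of $\rho(p)$. A \emph{tree} in $\F$ is a nonempty, prefix-closed subset $S\subseteq\F$ whose paths end at distinct locations. We write $\dom S$ for the set of these locations. An \emph{exit} of $S$ is a path that is not in $S$ but whose parent is in $S$.
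\end{definition}

Here $(s-1,r)$ is immediately west, and $(s,r)$ is immediately east, of $\left(s-\frac12,r\right)$. A family is finite, and no step of its paths crosses $\rho(p)$. The example to keep in mind is the set of all paths that can grow from $(p,t)$ without crossing the ray and without hitting the tiles already placed. An exit need not belong to $\F$. Any two exits of a tree are comparable in the left-to-right order.

\begin{definition}
\label{def:hard}
Let $S$ be a tree in $\F$. An exit $E$ of $S$ is
\begin{enumerate}
\item a \emph{return} if its last step crosses $\rho(p)$, necessarily westward;
\item \emph{enclosed} if its last location is not in the component of $\mathbb{R}^2\setminus[\dom S]$ that contains $o$;
\item \emph{blocked} if $E\notin\F$ and $E$ is not a return;
\item \emph{settled} if it is a return, is enclosed, is blocked, or is left of a blocked exit of $S$.
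\end{enumerate}
A \emph{solution} of $\F$ is a tree $S$ in $\F$ such that $q\notin\dom S$ and every exit of $S$ is settled. A family with no solution is \emph{hard}.
\end{definition}

An exit that ends in $\dom S$ counts as enclosed. Intuitively, a blocked exit has run into something older. As it has not crossed the ray, it closes a loop that separates all exits to its left from $q$. So a solution is a way to grow from the entry after which only the returns can still lead to $q$.

Our first lemma provides a hard family at the first gate.

\begin{lemma}
\label{lem:start}
Either $\T$ or its mirror image has a hard family at gate $-a$.
\end{lemma}

If this failed, then we could shut down the paths that come through $G_{-a}$ one after another. Returns may cause new paths to arrive, even on the opposite side of the earlier ones after winding around the seed. We keep the used part of the gate contiguous and always treat the arrival next to it, using $\T$ on one side and its mirror image on the other.

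The second lemma carries a hard family to the next gate and makes it smaller.

\begin{lemma}
\label{lem:advance}
Assume: $-a\leq s<-1$, and $\F$ is a family at gate $s$. If $\F$ is hard, then there is a hard family $\F'$ at gate $s+1$ with $|\F'|<|\F|$.
\end{lemma}

To prove it, we search $\F$ from left to right. Whenever the current path crosses $G_{s+1}$ and the ray of the crossing is unobstructed, we graft on a solution of the family that starts there. If all these solutions exist, then the search ends with a solution of $\F$.

The third lemma is the heart of the argument. It is the only step that translates paths.

\begin{lemma}
\label{lem:merge}
Assume: $\F$ is a family at gate $s$ with entry $(p,t)$; $\F'$ is a family at gate $s'>s$ with entry $(p+v,t)$; and $v=(v_x,v_y)$ satisfies $|v_y|\leq b$. If $\F$ and $\F'$ are hard, then $\F\cap(\F'-v)$ is a hard family at gate $s$.
\end{lemma}

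A solution of the intersection can be placed at either entry. Its rightmost blocked exit is blocked in one of the two families, and in that family it settles every exit to its left. If we have to use the eastern entry, then the solution still misses $q$, because $q-v$ lies in the empty rectangle $Z$.

The full proofs of the three lemmas are in Section~\ref{sec:appendix}. Together they give Theorem~\ref{thm:notch}.

\begin{proof}[Proof of Theorem~\ref{thm:notch}]
By Lemma~\ref{lem:start}, after passing to the mirror image if necessary, there is a hard family at gate $-a$. By Lemma~\ref{lem:advance}, there is one at every gate. Let $\F_s$ be a hard family at gate $s$ of minimum cardinality. Lemma~\ref{lem:advance} gives
\[
|\F_{-a}|>|\F_{-a+1}|>\cdots>|\F_{-1}|.
\]
Divide the $H$ rows into $\lceil H/(b+1)\rceil$ bands of at most $b+1$ consecutive rows. If $a>|T|\cdot\lceil H/(b+1)\rceil$, then for some $s<s'$ the entries of $\F_s$ and $\F_{s'}$ have the same tile type and lie in the same band. Lemma~\ref{lem:merge} then gives a hard family at gate $s$ with at most $|\F_{s'}|<|\F_s|$ paths. This contradicts the choice of $\F_s$.
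\end{proof}

The assumption about the seed can be dropped when there are two empty rectangles that face in opposite directions.

\begin{corollary}
\label{cor:walls}
Assume: $Y$ is a polyomino lying in $H$ consecutive rows; $a\in\Z^+$ and $b\in\N$; $q,q'\in Y$; and $Y$ is disjoint from both
\[
q+\left(\{-a,\ldots,-1\}\times\{-b,\ldots,b\}\right)\quad\text{and}\quad q'+\left(\{1,\ldots,a\}\times\{-b,\ldots,b\}\right).
\]
If $q_x-q'_x>2a$, then $K^1_{SA}(Y)\geq a/\lceil H/(b+1)\rceil$.
\end{corollary}

\begin{proof}
The column of the seed is less than $q_x-a$ or greater than $q'_x+a$. In the first case, apply Theorem~\ref{thm:notch} with $R=Y$. In the second, exchange east and west and apply it to $q'$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Say that $X$ has a \emph{west wall} at $x$ if, for some $y$, $(x,y)\in X$ and $(x-1,y)\notin X$. Say that it has an \emph{east wall} at $x$ if, for some $y$, $(x-1,y)\in X$ and $(x,y)\notin X$. Define south and north walls in the same way.

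Suppose that some $x_0$ is at least the coordinate of every west wall and at most that of every east wall, and that some $y_0$ similarly lies between the south and north walls. Take an interior point of a square of $\overline X$ whose segment to $(x_0,y_0)$ meets no lattice point before its end. This segment cannot leave $\overline X$. For example, to leave through a west wall it would have to be moving west, and so it would be strictly east of $x_0$. Such points are dense in the closed set $\overline X$, so $X$ is star-shaped.

Hence, after exchanging the axes if necessary, $X$ has a west wall at $x_1$, in some row $y_1$, and an east wall at $x_2<x_1$, in some row $y_2$. The bound is trivial for $c=1$. For $c\geq2$, apply Corollary~\ref{cor:walls} to $X^c$ with
\[
a=\lfloor c/2\rfloor,\quad b=\lfloor(c-1)/2\rfloor,\quad q=(cx_1,\,cy_1+b),\quad q'=(cx_2-1,\,cy_2+b),\quad H=cd.
\]
Each of the two rectangles lies in an empty $c\times c$ block, and $q_x-q'_x\geq c+1>2a$. Since $b+1\geq c/2$, we get $K^1_{SA}(X^c)\geq\frac{a}{2d}\geq\frac{c-1}{4d}$.
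\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:frame}]
We may assume that $mc\geq2$. The shape $F_m^c$ has $3c$ rows, and its hole has $c$ rows and $mc$ columns. Let $q$ and $q'$ be the locations just east and just west of the hole in a middle row. Corollary~\ref{cor:walls}, with $a=\lfloor mc/2\rfloor$ and $b=\lfloor(c-1)/2\rfloor$, gives $K^1_{SA}(F_m^c)\geq\frac a6\geq\frac{mc-1}{12}$.
\end{proof}

The hole is not essential. The same proof applies if the frame is opened by deleting one cell from its top side. Corollary~\ref{cor:walls} also applies to shapes with fine features. For instance, the central hole of the stage of the discrete Sierpinski carpet with side $N=3^k$ shows that this stage needs at least $\lfloor N/6\rfloor/6$ tile types.

\section{The upper bound}
\label{sec:upper}

The matching upper bounds are an easy adaptation of the comb of Rothemund and Winfree \cite{RotWin00}. Since $|F_m|=2m+6$, the next theorem completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:frame}.

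\begin{theorem}
For every polyomino $X$ and every $c\in\Z^+$, $K^1_{SA}(X^c)\leq K^1_{USA}(X^c)\leq5c|X|$.
\end{theorem}

\begin{proof}
The borders of the $c\times c$ blocks of $X^c$ form a connected set of at most $4c|X|$ locations. Choose a spanning tree of this set. Give each location its own tile type and each tree edge its own glue, and use any of these tiles as the seed. If $c\leq2$, we are done.

Otherwise, add tile types $f_1,\ldots,f_{c-2}$ and new glues $g_1,\ldots,g_{c-2}$. Type $f_i$ has south glue $g_i$ and, if $i<c-2$, north glue $g_{i+1}$. Put $g_1$ on the north side of every non-corner tile in the bottom row of a block. All glues mentioned have strength 1, and all others have strength 0.

By induction on the order of growth, every tile is placed as intended and the south neighbor of every $f_i$ is present. Indeed, a positive glue that faces an empty location is then a tree glue or a north glue $g_i$, and only the intended tile type matches it. So the borders and the interior columns fill up, and the unique terminal assembly has domain $X^c$.
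\end{proof}

\section{Future work}
\label{sec:future}

We showed that $K^1_{SA}(X^c)=\Theta(c)$ whenever $X$ is not star-shaped. The main remaining question is whether this also holds for star-shaped $X$, and in particular for the square. Our proof uses the fact that a location slightly closer to the seed than $q$ lies outside the shape, and a square has no such $q$. A second question is whether the dependence on $H$ in Theorem~\ref{thm:notch} can be removed. Does every polyomino with an $a\times a$ hole need $\Omega(a)$ tile types, however tall it is?

\appendix

\section{Lower bound appendix}
\label{sec:appendix}

We prove Lemmas~\ref{lem:start}, \ref{lem:advance} and~\ref{lem:merge}. The first two proofs share the following observation.

\begin{observation}
\label{obs:left}
Assume: $B$ is an exit of a tree $S$; $\Gamma$ is an oriented simple closed polygonal curve that follows $B$ from its beginning at least to the midpoint of its last step; and the paths of $S$ meet $\Gamma$ only within the parent of $B$. If an exit $E$ of $S$ is equal to or left of $B$, then either the last step of $E$ meets $\Gamma$ after its starting point, or $E$ ends on the left side of $\Gamma$.
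\end{observation}

\begin{proof}
If $E=B$, the first alternative holds. Suppose that $E$ parts from $B$ by placing a different tile type at the same location. That prefix of $E$ is not in $S$, because it either repeats a location of $S$ or meets $\Gamma$ beyond the parent of $B$. So it is all of $E$, and the first alternative holds again. Otherwise $E$ turns off $\Gamma$ into the left side, and it cannot meet $\Gamma$ again before its last step.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:start}}

Suppose that every family at gate $-a$ has a solution, both for $\T$ and for its mirror image. Write $G=G_{-a}$ and $z=z_{-a}$.

\medskip\noindent\underline{Ends and fences.}
Let $\alpha$ be producible. A \emph{port} of $\alpha$ is a point $\mu(p)$, where $p\in\dom\alpha$ lies in column $-a$. The \emph{first end} of $\alpha$ is the open arc of $G$ from $z$ to the first port, and the \emph{last end} is the open arc from the last port to $z$. If there are no ports, both ends are $G\setminus\{z\}$. The ends do not meet $[\dom\alpha]$. Let $D(\alpha)$ be the union of $[\dom\alpha]$, the half-steps joining the ports to their tiles, the two ends, and $z$. Let $U(\alpha)$ be the component of $\mathbb{R}^2\setminus D(\alpha)$ that contains $o$.

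A \emph{fence} of $\alpha$ is a simple closed curve in $D(\alpha)$ that contains both ends and is oriented along them like $G$. One exists because $\dom\alpha$ is connected. The segment $J$ leaves $z$ on the left of any fence, so $U(\alpha)$ lies on its left side. We note three facts.
\begin{enumerate}
\item[(a)] A location immediately west of an end is on the fence or on its right side. So it is not in $U(\alpha)$.
\item[(b)] A location immediately east of an end is in $U(\alpha)$: follow the inner side of the end until it reaches $J$.
\item[(c)] If $q\notin\dom\alpha$, then $q\in U(\alpha)$, by following $J$.
\end{enumerate}

Call $\alpha$ \emph{guarded} if $q\notin\dom\alpha$ and, for every attachment $(u,w)$ with $w\in U(\alpha)$, the step $uw$ crosses an end of $\alpha$. The seed is guarded, since it is outside $G$ and $U(\sigma)$ is the inside of $G$. Let $\alpha$ be a guarded assembly with as many tiles as possible. We will construct a larger one.

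\medskip\noindent\underline{All attachments lead into $U(\alpha)$.}
Suppose that $\beta$ results from $\alpha$ by adding a tile at some $w\notin U(\alpha)$. By (c), $w\neq q$. By (b), $\beta$ has the same ends as $\alpha$, so $U(\beta)\subseteq U(\alpha)$. Consider a new attachment $(w,w')$ with $w'\in U(\beta)$. The step $ww'$ must meet $D(\alpha)$. Both of its locations are in $R\setminus\dom\alpha$, so it can only meet an end. Thus $\beta$ is guarded, contrary to the choice of $\alpha$.

It follows, using (a), that every attachment of $\alpha$ crosses an end eastward. There is at least one attachment, because an assembly without a tile at $q$ is not terminal. Reflection in the $x$-axis exchanges the two ends and preserves guardedness. So we may assume that some attachment crosses the last end. Choose the one that crosses it earliest along $G$, let $(p,t)$ be a tile that it allows, and let $\alpha_1$ be $\alpha$ with this tile added. Then $\rho(p)$ is the closure of the last end of $\alpha_1$, and
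\begin{equation}
\label{eq:old}
\text{every attachment $(u,w)$ of $\alpha$ with $w\neq p$ crosses an end of $\alpha_1$.}
\end{equation}

\noindent\underline{The family.}
We choose a fence $\Phi$ of $\alpha_1$. If $\alpha$ has no ports, let $\Phi=G$. Otherwise let $\Phi$ run from the first port through $[\dom\alpha]$ to the west neighbor of $p$, and from there to $\mu(p)$. In both cases $\Phi$ reaches $\mu(p)$ from the north or the west and leaves it southward, so $p$ is on the left side of $\Phi$.

Let $\F$ consist of all paths from $(p,t)$ that avoid $\dom\alpha$ and cross no end of $\alpha_1$. Each of them can be grown onto $\alpha$, so it lies in $R$. After reaching $p$ it does not meet $\Phi$, so it stays on the left side and never visits a location immediately west of $\rho(p)$. Hence $\F$ is a family. Let $S$ be a solution of $\F$, and let $\alpha_2$ be the producible assembly obtained by adding the tiles of $S$ to $\alpha$. It is larger than $\alpha$ and has no tile at $q$.

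We claim that
\begin{equation}
\label{eq:inside}
U(\alpha_2)\text{ is contained in the left side of }\Phi.
\end{equation}
The ends of $\alpha_2$ are contained in those of $\alpha_1$. Its first and last ports can be joined using the paths of $S$, half-steps to these ports, and the part of $\Phi$ between the first port of $\alpha_1$ and $\mu(p)$. So $\alpha_2$ has a fence $\Phi_2$ that avoids the right side of $\Phi$. That right side is connected and contains the points just west of $z$, so it is contained in the right side of $\Phi_2$. The left side of $\Phi_2$ is open, so it also avoids the closure of the right side of $\Phi$. This proves \eqref{eq:inside}.

\medskip\noindent\underline{The assembly $\alpha_2$ is guarded.}
Suppose that $(u,w)$ is an attachment of $\alpha_2$, that $w\in U(\alpha_2)$, and that $uw$ crosses no end of $\alpha_2$.

Then $uw$ crosses no end of $\alpha_1$ either. If it did, $w$ would be east of the crossing point, by (a) and \eqref{eq:inside}. The closed half-step from $w$ to that point would avoid $D(\alpha_2)$, putting a point of $\Phi$ in $U(\alpha_2)$, contrary to \eqref{eq:inside}.

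By \eqref{eq:old}, we have $u\in\dom S$. So $uw$ is the last step of an exit $E$ of $S$, which is not a return. It is not enclosed, because $w\in U(\alpha_2)$. Since it is settled, it is equal to or left of a blocked exit $B$. The last step of $B$ crosses the first end of $\alpha_1$ or ends in $\dom\alpha$. We close $B$ into a simple curve $\Gamma$.
\begin{itemize}
\item If its last step crosses the first end, follow $B$ to the crossing point, and then follow $\Phi$ forward to $\mu(p)$.
\item Otherwise, follow $B$ to its last location, then a simple route in $[\dom\alpha]$ to the west neighbor of $p$, and then go to $\mu(p)$.
\end{itemize}
In both cases $\Gamma$ avoids $J$ and meets $\rho(p)$ only at $\mu(p)$. There it arrives from the north or the west and leaves eastward, so $\rho(p)$ leaves $\Gamma$ on the right. Following $\rho(p)$ and $J$ shows that $o$ is on the right side of $\Gamma$. Moreover, $\Gamma\subseteq D(\alpha_2)\cup\Phi$, so $\Gamma$ avoids $U(\alpha_2)$ by \eqref{eq:inside}. Hence $w$ is on the right side of $\Gamma$.

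However, $w$ is empty in $\alpha_2$ and $uw$ crosses no end of $\alpha_1$, so this step does not meet $\Gamma$ after $u$. By Observation~\ref{obs:left}, $w$ is on the left side of $\Gamma$. This contradiction shows that $\alpha_2$ is guarded, which in turn contradicts the choice of $\alpha$.\qed

\subsection{Proof of Lemma~\ref{lem:advance}}

Let $(p,t)$ be the entry of $\F$, and let $\rho=\rho(p)$. Suppose that every family at gate $s+1$ with fewer than $|\F|$ paths has a solution. We construct a solution of $\F$.

Call a path $P\in\F$ \emph{exposed} if its last step crosses $G_{s+1}$ eastward, into a location $p'$, and no earlier step crosses $\rho(p')$. In this case we write $\rho_P=\rho(p')$, and the last tile of $P$ is an entry at gate $s+1$. For a path $Q$ from that entry, $PQ$ denotes $P$ continued by $Q$, with the common tile written once.

Start with the tree $S$ that consists of the entry alone. As long as $S$ has an exit that is not settled, \emph{choose} the leftmost such exit $P$. Note that $P\in\F$ and that $P$ ends outside $\dom S$. Then do the following.
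\begin{itemize}
\item If $P$ is not exposed, add $P$ to $S$.
\item If $P$ is exposed, let $\F'$ consist of the paths $Q$ from its last tile such that $PQ\in\F$, $Q$ avoids $\dom S$, and no step of $Q$ crosses $\rho_P$. Take a solution $S'$ of $\F'$, and add $PQ$ to $S$ for every $Q\in S'$. We call this a \emph{graft} at $P$.
\end{itemize}
Each round yields a larger tree in $\F$, so the procedure stops, and then all exits are settled. A blocked exit is never added to $S$, and an enclosed exit stays enclosed, so a settled exit stays settled. Consequently, every chosen exit extends, or is right of, every exit chosen before it.

We show in three steps that grafts are well defined, that a graft settles all new exits except those crossing its ray, and that $q$ is never covered.

\medskip\noindent\underline{Step 1: $\F'$ is a family with fewer paths than $\F$.}
Consider a round in which the chosen exit $P$ is exposed and ends at $p'$. Let $C$ be the closed curve that follows $P$ from $\mu(p)$ to $\mu(p')$, then $\rho_P$ to $z_{s+1}$, then $J$ westward to $z_s$, and then $\rho$ backward to $\mu(p)$. It is simple because $P$ is exposed. Its right side borders $\rho_P$ on the west and $\rho$ on the east. Hence
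\begin{equation}
\label{eq:right}
\parbox{0.8\linewidth}{a location of $R$ that is immediately west of $\rho_P$, or immediately east of $\rho$, lies on $C$ or on its right side.}
\end{equation}
At $\mu(p')$ the curve turns from east to south, so $p'$ is on its left side. After reaching $p'$, a path of $\F'$ does not meet $C$, so all its locations are on the left side. By \eqref{eq:right}, $\F'$ is a family. The map $Q\mapsto PQ$ is an injection into $\F$ that misses the one-tile path. So $|\F'|<|\F|$, and the solution $S'$ exists.

For the next step we also need that, before the graft,
\begin{equation}
\label{eq:debris}
\text{every path of $S$ that is right of $P$ ends on the right side of $C$.}
\end{equation}
Let $W$ be such a path, added in the round that chose $P_0$. If $P_0$ were left of $P$, then $W$ would be too. So $P_0$ is a proper prefix of $P$. Then $W\neq P_0$, and that round was a graft. Since $P$ is exposed, the last step of $P_0$ crosses $G_{s+1}$ at a point before $\rho_P$, which gives $\rho_P\subseteq\rho_{P_0}$. Thus $W$ does not cross $\rho_P$. It does not cross $\rho$ either, and it shares no location with $P$ after they part. So it turns off $C$ to the right and never meets $C$ again.

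\medskip\noindent\underline{Step 2: after a graft at $P$, an exit extending $P$ is settled or its last step crosses $\rho_P$.}
Write $S$ for the tree before the graft and $S^+$ for the tree after it. An exit of $S^+$ that extends $P$ has the form $PE$, where $E$ is an exit of $S'$. If $E$ is a return for $\F'$, then its last step crosses $\rho_P$. If $E$ is enclosed for $S'$, then $PE$ is enclosed for $S^+$. In the remaining case, $E$ is equal to or left of an exit $B$ of $S'$ that is blocked for $\F'$.

Let $uw$ be the last step of $B$. It does not cross $\rho_P$, because $B$ is not a return. It does not cross $\rho$ either. Indeed, $u$ is not immediately west of $\rho$, as it lies on a path of $\F$, and it is not immediately east of $\rho$, by \eqref{eq:right}.

\emph{Case 1: $w\notin\dom S$.} Then $PB$ is a path, and so it is an exit of $S^+$. It is not in $\F$, since otherwise $B\in\F'$, and it is not a return. So it is blocked, and $PE$ is settled.

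\emph{Case 2: $w\in\dom S$.} Let $W\in S$ end at $w$. The step $uw$ starts on the left side of $C$ and meets $C$ at most in $w$. By \eqref{eq:debris}, either $W$ is left of $P$, or $W$ is a prefix of $P$ and the step arrives at $w$ from the left of $P$.

Let $g$ be the last common location of $P$ and $W$. Let $\Gamma$ follow $P$ from $g$ to $p'$, then $B$ to $w$, and then $W$ backward to $g$. This curve consists of a route in the tree $S^+$ and the extra step $uw$, which is not a step of the tree. So it is a simple closed curve contained in $[\dom S^+]$, and it avoids $\rho$ and $J$.

The curve $\Gamma$ arrives at $g$ from the left of $P$ and leaves along $P$. Therefore the part of $P$ before $g$, including the initial half-step, is on the right side of $\Gamma$. Following this part back to $\mu(p)$, and then following $\rho$ and $J$, shows that $o$ is on the right side of $\Gamma$.

Now apply Observation~\ref{obs:left} to $S'$, $B$ and $\Gamma$. Since $\Gamma$ is made of unit grid segments, $E$ ends on $\Gamma$ or on its left side. So $PE$ is enclosed for $S^+$.

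\medskip\noindent\underline{Step 3: no path of $S$ ever ends at $q$.}
The entry is not at $q$, and a graft does not cover $q$, because $S'$ is a solution. Suppose that a chosen exit $P$ ends at $q$. It crosses $G_{s+1}$ at least once. Among its crossing points, let $x$ be the last one \emph{in the order of the gate}. Let $\rho'$ be the part of $G_{s+1}$ from $x$ to the finish, and let $P_0$ be the prefix of $P$ whose last step passes through $x$. No other step of $P$ crosses $\rho'$.

Form the simple closed curve $C$ as in Step 1, from the part of $P$ up to $x$, the arc $\rho'$, a piece of $J$, and $\rho$. At $z_{s+1}$ it turns from south to west. So the part of $J$ east of $z_{s+1}$, and with it $q$, is on the left side of $C$. If $P$ passed through $x$ westward, it would enter the right side of $C$ and stay there. Thus it passes eastward, and $P_0$ is exposed.

Since $s+1<0$, the path $P_0$ is a proper prefix of $P$, so it is already in $S$. Being exposed, it was added by a graft, say at $P_1$, where $P_1$ is a prefix of $P_0$. Either $P_1=P_0$, or the last step of $P_0$ does not cross $\rho_{P_1}$. In both cases $\rho_{P_1}\subseteq\rho'$.

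Let $P_2$ be the shortest prefix of $P$ that was not in the tree just after that graft. It is longer than $P_0$, and it was then an exit extending $P_1$. It is chosen in a later round, so it was not settled. By Step 2, its last step crosses $\rho_{P_1}$, and hence $\rho'$. This contradicts the choice of $x$.

So the final tree is a solution of $\F$.\qed

\subsection{Proof of Lemma~\ref{lem:merge}}

The set $\F''=\F\cap(\F'-v)$ is a prefix-closed subset of $\F$ that contains the one-tile path $(p,t)$. So it is a family at gate $s$. Suppose that it has a solution $S$. Then $S$ is a tree in $\F$, $S+v$ is a tree in $\F'$, and $E\mapsto E+v$ is an order-preserving bijection between their exits. Since $1\leq v_x\leq a-1$ and $|v_y|\leq b$, both $q-v$ and $o-v$ belong to $Z$.

\medskip\noindent\underline{Neither tree covers $q$.}
We have $q\notin\dom S$ because $S$ is a solution. We have $q\notin\dom(S+v)$ because $q-v\in Z$ and $\dom S\subseteq R$.

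\medskip\noindent\underline{The bijection preserves enclosed exits.}
The segment from $o$ to $o-v$ lies in the convex hull of $Z$, so it avoids $[\dom S]$. Hence $[\dom S]$ separates a location from $o$ exactly when it separates that location from $o-v$.

\medskip\noindent\underline{The bijection preserves returns.}
If $E$ or $E+v$ is a return, then the last step of $E$ goes west from some $(s,r)\in\dom S$. Both $(s,r)$ and $(s',r+v_y)$ are in $R$ and lie in columns of $Z$, so $|r|>b$ and $|r+v_y|>b$. As $|v_y|\leq b$, the numbers $r$ and $r+v_y$ have the same sign. The same holds for $y$ and $y+v_y$, where $p=(s,y)$. By \eqref{eq:ray}, the step crosses $\rho(p)$ if and only if its translate crosses $\rho(p+v)$.

\medskip
If no exit of $S$ is blocked for $\F''$, then every exit is a return or is enclosed, and $S$ is a solution of $\F$. Otherwise, let $B$ be the rightmost exit that is blocked for $\F''$. Every exit of $S$ is a return, is enclosed, or is equal to or left of $B$. Since $B\notin\F''$, there are two cases.
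\begin{itemize}
\item If $B\notin\F$, then $B$ is blocked for $\F$, and $S$ is a solution of $\F$.
\item If $B+v\notin\F'$, then $B+v$ is blocked for $\F'$, and $S+v$ is a solution of $\F'$.
\end{itemize}
Each outcome contradicts the hardness of $\F$ or of $\F'$. Hence $\F''$ is hard.\qed

\end{document}
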